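\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Chat}{\widehat{\mathbb{C}}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\NM}{\mathcal{N}}
\newcommand{\QM}{\mathcal{Q}}

\title[Bounded hyperbolic components of Newton maps]
{On the Boundedness of Hyperbolic Components of Newton Maps in Every Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the bounded hyperbolic components in the moduli space of Newton maps of any degree $d\geq 3$.
A component is bounded if and only if its maps have degree two on the immediate basin of every root.
This was known for $d=3$ and $d=4$.
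Boundedness is deduced from a compactness theorem that does not assume hyperbolicity.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Milnor asked how one can tell whether a hyperbolic component has compact closure in moduli space \cite{Mil93}.
Thurston's compactness theorem for acylindrical $3$-manifolds \cite{Thu86} suggests that the answer should be visible in the topology of a single map.
Newton maps form a natural family in which to pose the question, and so far it has been answered for them in degrees three \cite{RWY} and four \cite{NP,GN}.

Lodge, Luo and Mukherjee \cite{LLM} found such a criterion for pared deformation spaces of critically fixed anti-rational maps.
Their key idea is that a degenerating sequence produces a circle which cuts an invariant graph, while the limiting dynamics allows only very special edges to cross this circle.
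A sufficiently connected graph therefore prevents degeneration.
We use this idea to solve the boundedness problem for Newton maps in all degrees. We will prove the following.
\begin{itemize}
\item (Classification.) A hyperbolic component of Newton maps is bounded exactly when all immediate root basins have degree two (Theorem \ref{thm:main}).
\item (Compactness.) Newton maps with such basins, hyperbolic or not, can degenerate only if a combinatorial invariant, the \emph{connection depth}, tends to infinity (Theorem \ref{thm:depth}).
\item (Attracting fixed points.) The classification persists when the multipliers of the roots are allowed to vary in a compact disk (Corollary \ref{cor:pared}).
\end{itemize}

\subsection*{Newton maps and their hyperbolic components}
The \emph{Newton map} of a polynomial $p$ with $d\geq 2$ simple roots $\xi_1,\dots,\xi_d$ is
\begin{equation}\label{eq:newton}
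f(z)=z-\frac{p(z)}{p'(z)}=z-\Big(\sum_{j=1}^d\frac1{z-\xi_j}\Big)^{-1}.
\end{equation}
It has degree $d$. Its fixed points are the roots, which are superattracting, and $\infty$, which is repelling.
Its Julia set is connected \cite{Shi}, so the immediate basin $B_j$ of $\xi_j$ is simply connected.

The moduli space $\NM_d$ consists of these maps up to affine conjugacy.
A subset of $\NM_d$ is \emph{bounded} if it has compact closure, that is, if the ratio between the largest and the smallest distance of two roots is bounded on it.
A \emph{hyperbolic component} is a connected component of the set of maps in $\NM_d$ all of whose critical points converge to attracting cycles.
The degrees of $f\colon B_j\to B_j$ are constant on each component.

\begin{theorem}\label{thm:main}
Let $d\geq3$. A hyperbolic component $\mathcal H\subset\NM_d$ is bounded if and only if its maps have degree two on the immediate basin of every root.
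\end{theorem}

Thus $\mathcal H$ is bounded whenever the $d-2$ free critical points lie outside $B_1\cup\dots\cup B_d$.
They may be captured by the roots or attracted to other cycles, in any combination.

\subsection*{Connection depth and compactness}
Let $\QM_d$ be the set of Newton maps of degree $d$ that have degree two on every $B_j$.
A \emph{bubble of level $N$} is a component of $f^{-N}(B_1\cup\dots\cup B_d)$.
A \emph{chain of level $N$} is a finite sequence of such bubbles in which the boundaries of any two consecutive terms share a point of $f^{-N}(\infty)\setminus\{\infty\}$.
The \emph{connection depth} $\nu(f)$ is the least $N$ such that any two immediate basins are joined by a chain of level $N$.

All the $B_j$ meet at $\infty$, and $\nu(f)$ records when they become connected without using that point.
We will see that $\nu$ is finite on $\QM_d$ (Corollary \ref{cor:finite}).

\begin{theorem}\label{thm:depth}
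For all $d\geq 3$ and $N\geq 1$, the set $\{f\in\QM_d:\nu(f)\leq N\}$ is bounded in $\NM_d$.
\end{theorem}

When some of the roots form a tight cluster, we surround the cluster by a circle and show that no chain of bounded level can lead across it.
In contrast with \cite{LLM}, it is not enough to follow finitely many rays.
A captured critical orbit may enter $B_j$ arbitrarily close to $\partial B_j$, and at an arbitrary angle, so we have to control entire immediate basins.
Moreover, the rescaling limit of the cluster may have neutral cycles, or critical points that map to $\infty$, so its puzzle need not survive perturbation.
The main new ingredient is Theorem \ref{thm:uniform}, which gives uniform control of the basins near $\infty$ with no assumption on the critical orbits of the limit.

\subsection*{Rational maps with $d$ attracting fixed points}
Let $\mathcal K$ be a hyperbolic component in the moduli space $\mathcal M_d$ of all rational maps of degree $d\geq 3$, and suppose that its maps have $d$ attracting fixed points.
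For $0\leq r<1$, let $\mathcal K(r)\subset\mathcal K$ be the subset where their multipliers have modulus at most $r$.

\begin{cor}\label{cor:pared}
The set $\mathcal K(r)$ has compact closure in $\mathcal M_d$ if and only if its maps have degree two on the immediate basin of every attracting fixed point.
\end{cor}

\subsection*{Outline of the paper}
In \S\ref{sec:graph} we study a single map in $\QM_d$ near its repelling fixed point.
In \S\ref{sec:deg} we prove the uniform estimate for sequences.
Theorem \ref{thm:depth}, Theorem \ref{thm:main} and Corollary \ref{cor:pared} are deduced in \S\ref{sec:bdd}.

\subsection*{Notes and references}
Roesch, Wang and Yin \cite{RWY} described the hyperbolic components of cubic Newton maps.
Nie and Pilgrim \cite{NP} proved that quartic components with two free attracting cycles are bounded.
The closest earlier work is that of Gao and Nie \cite{GN}, who completed the quartic classification by perturbing finite graphs of internal rays.
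They remark that they do not expect their control to carry over to higher degrees.
For boundedness in other families, see \cite{Eps,DL}.

The unboundedness half of Theorem \ref{thm:main} is the easier one. It belongs to the line of results in \cite{Mak,Tan,GN}, and our short proof follows the treatment of quasi-fixed critical points in \cite{LLM}.

The results of \S\ref{sec:graph} are known in closely related forms from the theory of Newton graphs and Newton puzzles \cite{DMRS,DLSS,WYZ}, and the fixed point count used there is in the spirit of \cite{RS}.
We claim no novelty for them, but we give direct proofs of the versions that we need.

\section{The invariant graph at infinity}\label{sec:graph}
In this section $d\geq2$ and $f\in\QM_d$ is arbitrary. The objectives are
\begin{itemize}
\item to show that the preimages of the fixed rays cut out arbitrarily small neighborhoods of $\infty$ (Theorem \ref{thm:shrink});
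\item to deduce that each $B_j$ approaches $\infty$ at only one prime end, and that $\nu(f)<\infty$ (Corollaries \ref{cor:one} and \ref{cor:finite}).
\end{itemize}

\subsection{Pieces and corners}
Let $\psi_j\colon\D\to B_j$ be the conformal isomorphism with $f(\psi_j(w))=\psi_j(w^2)$.
The fixed ray $\psi_j([0,1))$ lands at a fixed point in the Julia set, hence at $\infty$. Put
$$
T=\{\infty\}\cup\bigcup_{j=1}^d\psi_j\big(\{|w|\leq\tfrac12\}\cup[0,1)\big),\qquad T_N=f^{-N}(T).
$$
The sets $T_N$ are compact, locally connected and increasing, and each has finitely many components.
Every point of $T_N\setminus f^{-N}(\infty)$ is attracted to a root, and every point attracted to a root is interior to $T_N$ for large $N$.
With $\rho_N=2^{-2^{-N}}$, we have
\begin{equation}\label{eq:model}
\psi_j^{-1}(T_N)=\{|w|\leq\rho_N\}\cup\{w: w^{2^N}\in[0,1)\}.
\end{equation}
The finitely many components of $\Chat\setminus T_N$ are the \emph{pieces of level $N$}.

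Near a point $x\in f^{-N}(\infty)$, the set $T_N$ is a star of finitely many arcs, whose germ does not depend on $N$.
The star cuts a small neighborhood of $x$ into \emph{sectors}, and we call their germs the \emph{corners} at $x$.
Each corner at $x$ lies in one piece of level $N$.
The map $f$ sends corners homeomorphically to corners, and fixes each of the $d$ corners at $\infty$.
A piece is unbounded in $\C$ exactly when it contains a corner at $\infty$.

\begin{theorem}\label{thm:shrink}
Every neighborhood of $\infty$ contains all unbounded pieces of level $N$ once $N$ is large.
\end{theorem}

The proof occupies the next subsection.

\subsection{Persistent corners}
Fix a corner $a$ at $\infty$, and let $W_N$ be the piece of level $N$ containing it.
Then $W_{N+1}\subset W_N$, and $f\colon W_{N+1}\to W_N$ is proper.
Call a corner \emph{persistent} if it lies in $W_N$ for all large $N$.
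The image of a persistent corner is persistent.
Let $s\geq1$ be the number of persistent corners at $\infty$.

\begin{lem}\label{lem:compact}
Fix $N$, and choose a sector at each persistent corner over $f^{-N}(\infty)$.
For some $m$, the piece $W_{N+m}$ lies in the union of these sectors and a compact subset of $W_N$.
\end{lem}
\begin{proof}
Let $x\in\partial W_N$. If $x$ is attracted to a root, then some neighborhood of $x$ misses $W_{N+m}$ for large $m$.
Otherwise $x\in f^{-N}(\infty)$. For large $m$ all corners of $W_{N+m}$ at $x$ are persistent, so near $x$ this piece lies in the chosen sectors.
The lemma follows by compactness of $\partial W_N$.
\end{proof}

Let $\Gamma_N$ be the component of $T_N$ containing $T$. Then $f(\Gamma_{N+1})\subset\Gamma_N\subset\Gamma_{N+1}$.
Let $V_N$ be the component of $\Chat\setminus\Gamma_N$ containing $W_N$.
It is simply connected, and its Riemann map $\phi_N\colon\D\to V_N$ extends continuously to $\overline\D$.
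Write $C_N$ for its circle of prime ends.

The set $T_N\cap V_N$ is compact, so $W_N$ contains a collar of $C_N$ in $V_N$.
Hence the corners of $W_N$ at a point $x\in\Gamma_N\cap f^{-N}(\infty)$ are exactly the points of $C_N$ over $x$, and $f$ induces an orientation preserving covering $C_{N+1}\to C_N$.
Since $V_{N+1}\subset V_N$, corners that lie on both circles have the same cyclic order on both.

Choose $N_0\geq1$ so that for $N\geq N_0$:
\begin{enumerate}
\item every corner of $W_N$ over $f^{-1}(\infty)$ is persistent;
\item the set $\Gamma_N\cap f^{-1}(\infty)$ does not depend on $N$;
\item the set of critical values of $f$ in $W_N$ does not depend on $N$.
\end{enumerate}
Let $h$ be the inverse branch of $f$ fixing $\infty$. We take it on a small disk $O$ about $\infty$ that contains no finite critical value, with $h(O)\subset O$ and $h^i\to\infty$ uniformly on $O$.

\begin{lem}\label{lem:degree}
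For $N\geq N_0$, the degree of $f\colon W_{N+1}\to W_N$ is at most $s$.
\end{lem}
\begin{proof}
Let $V'$ be the component of $f^{-1}(V_N)$ containing $W_{N+1}$. As $\Gamma_N$ is forward invariant, $V'\subset V_N$.
The map $G=\phi_N^{-1}\circ f\circ\phi_N\colon\phi_N^{-1}(V')\to\D$ is proper, and it suffices to bound its degree $\delta$.

For $0\leq r<1$, the solutions of $G(z)=rz$ lie in the compact set $\{|G|\leq r\}$.
Their number, with multiplicity, is therefore independent of $r$ and equal to $\delta$.
If $z_*\in\overline\D$ is an accumulation point of solutions as $r\to1$, then $\phi_N(z_*)$ is fixed by $f$.
The roots are interior to $\Gamma_N$, so $z_*$ is one of the $s$ corners at $\infty$.

By reflection, $G$ extends conformally to a neighborhood of such a point $z_*$ and fixes it.
The iterates of its local inverse converge to $z_*$ on a full neighborhood, so $|G'(z_*)|>1$.
Thus at most one solution tends to $z_*$, and $\delta\leq s$.
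\end{proof}

\begin{lem}\label{lem:s}
We have $s=1$.
\end{lem}
\begin{proof}
Suppose that $s\geq2$, and let $N\geq N_0$. The corners at $\infty$ cut $C_N$ into $s$ open arcs.
The $i$-th arc of $C_{N+1}$ is mapped over the $i$-th arc of $C_N$ with $m_i\geq0$ additional full turns.
By Lemma \ref{lem:degree}, $1+\sum m_i\leq s$, so some $m_i$ vanishes.
Now $m_i=0$ means that the arc contains no corner over $f^{-1}(\infty)$. By (1) and (2), this does not depend on $N$.
So there are distinct corners $a',a''$ at $\infty$, and open arcs $I_N\subset C_N$ between them, such that $f\colon I_{N+1}\to I_N$ is a homeomorphism for all $N\geq N_0$.

From now on let $N=N_0$. The arc $I_N$ contains no persistent corner.
Indeed, such a corner would lie on $I_{2N}$, and $f^N$ would send it to a corner at $\infty$ lying on $I_N$.

Let $S',S''\subset O\cap W_N$ be the images under $\phi_N$ of small polar boxes about $a'$ and $a''$, and put
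$$
U=\phi_N\big(\{re^{i\theta}:1-\eta<r<1,\ e^{i\theta}\in I_N\}\big).
$$
By Lemma \ref{lem:compact}, we can choose $m$ and $\eta$ so that $U\subset W_N$ and
\begin{equation}\label{eq:collar}
U\cap W_{N+m}\subset S'\cup S''.
\end{equation}
The set $U$ is simply connected, and $U\cap S'$ and $U\cap S''$ are connected.
\smallskip

\noindent\textbf{Claim:} For each $i\geq0$ there is a branch $h_i\colon U\to W_{N+i}$ of $f^{-i}$ that equals $h^i$ on $U\cap(S'\cup S'')$.
\begin{proof}[Proof of Claim]
Take $h_0=\mathrm{id}$, and suppose that $h_i$ is given.
By \eqref{eq:collar}, $h_i(U)$ lies in $(O\setminus\{\infty\})\cup(W_{N+i}\setminus W_{N+i+m})$. By (3), it contains no critical value.
So there is a branch $h_{i+1}$ of $f^{-i-1}$ on $U$ that equals $h^{i+1}$ on $U\cap S'$, and its image lies in $W_{N+i+1}$.
Along $I_N$ it extends to the lift, under the covering $C_{N+i+1}\to C_N$, that starts at $a'$.
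This lift is $I_{N+i+1}$, which ends at $a''$.
Hence $h_{i+1}=h^{i+1}$ near $a''$, and so on all of $U\cap S''$.
\end{proof}

The maps $h_i$ omit $T$, so they form a normal family. They tend to $\infty$ on $U\cap S'$, hence locally uniformly on $U$.
Take a compact path in $U$ from $S'$ to $S''$. Its images shrink to $\infty$ and avoid the fixed rays, but their endpoints lie in different sectors at $\infty$. This is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shrink}]
Let $N=N_0$. By Lemmas \ref{lem:degree} and \ref{lem:s}, $f\colon W_{N+1}\to W_N$ has a conformal inverse $H$, and $H^i(W_N)=W_{N+i}$.
Since $H=h$ on a sector at $a$, we have $H^i\to\infty$ uniformly on that sector. By normality, the same holds on compact subsets of $W_N$.

As $f^N$ is injective on $W_{2N}$, the only persistent corner over $f^{-N}(\infty)$ is $a$.
Lemma \ref{lem:compact} gives $m$ such that $W_{N+m}$ lies in the union of that sector and a compact subset of $W_N$.
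Thus $W_{N+m+i}=H^i(W_{N+m})$ shrinks to $\infty$ as $i\to\infty$.
\end{proof}

\subsection{Two consequences}
For $N\geq1$, consider the box
$$
Q_N=\{re^{2\pi i\theta}:\rho_N<r<1,\ |\theta|<2^{-N}\}.
$$
By \eqref{eq:model}, $\psi_j$ maps each half of $Q_N\setminus[0,1)$ into an unbounded piece of level $N$.

\begin{cor}\label{cor:one}
For a sequence $w_i\in\D$, we have $\psi_j(w_i)\to\infty$ if and only if $w_i\to1$.
\end{cor}
\begin{proof}
If $w_i\to1$, apply the preceding remark and Theorem \ref{thm:shrink}.

Conversely, suppose that $\psi_j(w_i)\to\infty$ and $w_i\to e^{2\pi i\theta}$ with $0<\theta<1$.
Fix $N$. For large $i$, the point $\psi_j(w_i)$ lies in an unbounded piece of level $N$.
By \eqref{eq:model}, the closure of this piece contains a tail of the ray of angle $\theta$.
By Theorem \ref{thm:shrink}, this ray lands at $\infty$.

Let $\Theta\subset[0,1)$ be the set of angles of rays in $B_j$ that land at $\infty$. It contains $0$.
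Since $f$ is an orientation preserving homeomorphism near $\infty$, angle doubling maps $\Theta$ injectively into itself and preserves cyclic order.
It fixes $0$, so it is strictly increasing on $\Theta$.
The orbit of $\theta$ is then monotone in $(0,1)$, and converges on the circle to the fixed angle $0$ without reaching it.
This is impossible, because that fixed point is repelling.
\end{proof}

\begin{cor}\label{cor:finite}
The connection depth $\nu(f)$ is finite.
\end{cor}
\begin{proof}
Let $a$ be a corner at $\infty$, and let $N\geq N_0$.
By Lemma \ref{lem:s}, $\phi_N(C_N\setminus\{a\})$ is a connected subset of $T_N\setminus\{\infty\}$. It meets both fixed rays bounding $a$.
The closures of the finitely many bubbles of level $N$ cover $T_N$, and within $T_N$ two of them can meet only at points of $f^{-N}(\infty)$.
So the two immediate basins next to $a$ are joined by a chain of level $N$.
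Now let $a$ range over the $d$ corners at $\infty$.
\end{proof}

\section{Degeneration of immediate basins}\label{sec:deg}
Let $f_n$ be any sequence in $\QM_d$, with roots $\xi_{j,n}$, immediate basins $B_{j,n}$ and uniformizations $\psi_{j,n}$.
The objective of this section is to determine which bubbles can meet a large circle around the tightest cluster of roots.

\subsection{The rescaling limit}\label{subsec:limit}
Normalize $f_n$ so that $0$ and $1$ are two roots at minimal distance.
After passing to a subsequence and relabeling, there is $k\in\{2,\dots,d\}$ with
$$
\xi_{j,n}\to\xi_j\in\C\quad(j\leq k),\qquad \xi_{j,n}\to\infty\quad(j>k).
$$
The points $\xi_1,\dots,\xi_k$ are distinct. Let $g$ be the Newton map with these roots.
If $k=d$, then $f_n\to g$ in $\NM_d$.
In any case \eqref{eq:newton} shows that $f_n\to g$ locally uniformly on $\C$, in the spherical metric. Consequently,
\begin{equation}\label{eq:iterate}
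z_n\to z\ \text{ and }\ z,\dots,g^{m-1}(z)\in\C\quad\Longrightarrow\quad f_n^m(z_n)\to g^m(z).
\end{equation}
Since $g(z)/z\to1-1/k$ at $\infty$, we can fix $R$ such that $g$ is injective on $\{|z|>R/2\}$ and
\begin{equation}\label{eq:linear}
\tfrac13|z|\leq|g(z)|\leq\big(1-\tfrac1{2k}\big)|z|\qquad\text{for }|z|\geq R.
\end{equation}

\begin{lem}\label{lem:limit}
We have $g\in\QM_k$. For $j\leq k$, the maps $\psi_{j,n}$ converge locally uniformly to the uniformization $\psi_j$ of the immediate basin of $\xi_j$ for $g$.
\end{lem}
\begin{proof}
The univalent map $\psi_{j,n}$ sends $0$ to $\xi_{j,n}$, and omits $\infty$ and another convergent root. By Koebe's theorem, these maps are locally uniformly bounded.
Also $\psi_{j,n}'(0)=2/f_n''(\xi_{j,n})$ stays away from $0$.
So every subsequential limit $\psi$ is univalent and satisfies $g(\psi(w))=\psi(w^2)$.

The domain $\Omega=\psi(\D)$ lies in the immediate basin of $\xi_j$. The map $g\colon\Omega\to\Omega$ is proper, so $g(\partial\Omega)\subset\partial\Omega$.
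Hence no point of $\partial\Omega$ is attracted to $\xi_j$, and $\Omega$ is the whole immediate basin.
The functional equation determines $\psi$ uniquely.
\end{proof}

\subsection{Uniform control near infinity}
Lemma \ref{lem:limit} says nothing about the parts of $B_{j,n}$ that are hyperbolically far from the root.
The next theorem shows that Corollary \ref{cor:one} nevertheless holds uniformly in $n$.

\begin{theorem}\label{thm:uniform}
Let $j\leq k$. Along any subsequence, and for any points $w_n\in\D$,
$$
\psi_{j,n}(w_n)\to\infty\quad\Longleftrightarrow\quad w_n\to1.
$$
\end{theorem}

Equivalently, the following two statements hold.
For each $N$, the maps $\psi_{j,n}$ with $n$ large are uniformly bounded on $\D\setminus Q_N$.
For each $L$, there is $N$ such that $|\psi_{j,n}|>L$ on $Q_N$ for all large $n$.

We use the sets $T_N$ of the limit $g$ as barriers for the basins of $f_n$.
A barrier may leak near a preimage of $\infty$.
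However, a point passing through a leak has an iterate which is close to $\infty$ and hyperbolically closer to the root.
This suggests looking at the failure closest to the root.

\begin{proof}
We drop the index $j$. The sets $T_N$ and the pieces are those of $g$.
\smallskip

\noindent\textbf{The set up:}
By Theorem \ref{thm:shrink}, choose $N\geq1$ so that the unbounded pieces of level $N$ lie in $\{|z|>2R\}$. Put $Q=Q_{N+1}$.
Then $|\psi|\geq2R$ on $\overline Q\cap\D$.
By Corollary \ref{cor:one}, $\psi(\D\setminus Q)$ is bounded. So for some $N'$ it misses all unbounded pieces of level $N'$.
Choose $R'\geq R$ so that the disk $\{|z|\leq R'/2\}$ contains
\begin{itemize}
\item the set $\psi(\D\setminus Q)$;
\item all finite points of $g^{-N'}(\infty)$;
\item all bounded pieces of level $N'$.
\end{itemize}
Call $w\in\D$ \emph{bad for $n$} if
$$
w\in\overline Q\ \text{ and }\ |\psi_n(w)|\leq R,\qquad\text{or}\qquad w\notin Q\ \text{ and }\ |\psi_n(w)|\geq R'.
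$$
The bad points form a closed subset of $\D$.
Let $r_n$ be the least modulus of a bad point, and put $r_n=1$ if there is none.
By Lemma \ref{lem:limit}, $r_n\to1$. Below we pass to subsequences freely.
\smallskip

\noindent\textbf{Claim 1:} The theorem holds for sequences $w_n\in\D$ with $|w_n|\leq r_n$.
\begin{proof}[Proof of Claim 1]
Moving $w_n$ slightly, we may assume that $|w_n|<r_n$. Write $z_n=\psi_n(w_n)$.

Suppose that $w_n\to1$ and $z_n\to z\in\C$.
For each fixed $i$ and large $n$, the point $w_n^{2^i}$ lies in $Q$ and is not bad, so $|f_n^i(z_n)|>R$.
By \eqref{eq:iterate}, \eqref{eq:linear} and induction, $R\leq|g^i(z)|<\infty$ for all $i$.
This contradicts the contraction in \eqref{eq:linear}.

Suppose next that $z_n\to\infty$ and $w_n\to w\neq1$.
The segments $[0,w_n]$ stay away from $1$, so they miss $Q_{N+1+m}$ for some $m$ and all large $n$.
Choose $u_n\in[0,w_n]$ with $|\psi_n(u_n)|=3^{m+1}R'$.
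By \eqref{eq:iterate} and \eqref{eq:linear}, for large $n$ we have
$$
|\psi_n(u_n^{2^i})|=|f_n^i(\psi_n(u_n))|\geq R'\qquad(0\leq i\leq m).
$$
None of the points $u_n^{2^i}$ is bad, so all of them lie in $Q$.
This forces $u_n\in Q_{N+1+m}$, a contradiction.
\end{proof}

\noindent\textbf{Claim 2:} Suppose that $w_n\in\D$, $|w_n|\leq r_n$, $w_n\to w\in\partial\D$ and $\psi_n(w_n)\to z\in\Chat$. Let $M\geq0$.
\begin{enumerate}
\item[(a)] The conditions $z\in T_M$, $g^M(z)=\infty$ and $w^{2^M}=1$ are equivalent.
\item[(b)] If they fail, then $z$ lies in the closure of the piece of level $M$ that contains $\psi(tw)$ for $\rho_M<t<1$.
\end{enumerate}
\begin{proof}[Proof of Claim 2]
First, $z$ is not attracted to a root of $g$. Otherwise some $g^i(z)$ lies in the immediate basin of some $\xi_l$.
By Lemma \ref{lem:limit} and Hurwitz's theorem, $\psi_n(w_n^{2^i})=\psi_{l,n}(u_n)$ with $u_n$ in a compact subset of $\D$.
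Then $l=j$ and $u_n=w_n^{2^i}$, which contradicts $|w|=1$.
So $z\in T_M$ if and only if $g^M(z)=\infty$.

If $i\leq M$ is least with $g^i(z)=\infty$, then $\psi_n(w_n^{2^i})\to\infty$ by \eqref{eq:iterate}, and Claim 1 gives $w^{2^i}=1$.
If there is no such $i$, then $\psi_n(w_n^{2^M})$ has a finite limit, and Claim 1 gives $w^{2^M}\neq1$. This proves (a).

For (b), fix $t\in(\rho_M,1)$. For large $n$, the segment $[tw,w_n]$ lies in $\{|u|\leq r_n\}$.
We check that its image under $\psi_n$ misses $T_M$ for large $n$.
If not, there are points $u_n$ on these segments with $\psi_n(u_n)\in T_M$ and $u_n\to u\in[tw,w]$.
If $u\in\D$, then $\psi(u)\in T_M$, contrary to \eqref{eq:model}.
If $u=w$, then (a), applied to $u_n$, gives $w^{2^M}=1$, which is excluded.
So the image lies in a single piece. Since $\psi_n(tw)\to\psi(tw)$, it is the stated one.
\end{proof}

Now suppose that $r_n<1$ for infinitely many $n$.
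Take bad points $w_n$ with $|w_n|=r_n$, $w_n\to w\in\partial\D$ and $\psi_n(w_n)\to z$.
We may assume that they are all bad for the same reason.

In the first case $w_n\in\overline Q$ and $|z|\leq R$.
By Claim 1, $w\neq1$. Thus $w=e^{2\pi i\theta}$ with $0<|\theta|\leq2^{-N-1}$.
Claim 2(b) with $M=N$ places $z$ in the closure of an unbounded piece of level $N$. So $|z|\geq2R$, a contradiction.

In the second case $w_n\notin Q$ and $|z|\geq R'$.
Then the radius $[0,w)$ misses $Q$. In particular $w\neq1$, so $z\neq\infty$ by Claim 1.
By Claim 2 with $M=N'$, either $z$ is a finite point of $g^{-N'}(\infty)$, or it lies in the closure of a bounded piece of level $N'$.
So $|z|\leq R'/2$, again a contradiction.

Hence $r_n=1$ for all large $n$, and the theorem follows from Claim 1.
\end{proof}

\subsection{Basins far from the cluster}
Far from the cluster, the immediate basins of its roots are backward invariant, and those of the other roots are absent.

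\begin{prop}\label{prop:back}
There is $L\geq R$ with the following property. For every $L'>L$ and all sufficiently large $n$:
\begin{enumerate}
\item if $j\leq k$, $L\leq|z|\leq L'$ and $f_n(z)\in B_{j,n}$, then $z\in B_{j,n}$;
\item if $j>k$, then $B_{j,n}$ misses the disk $\{|z|\leq L'\}$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) By Theorem \ref{thm:uniform}, there are a box $Q=Q_M$ and a number $R'\geq R$ such that $|\psi_{j,n}|>R$ on $Q$ and $|\psi_{j,n}|<R'$ off $Q$, for all $j\leq k$ and large $n$. Put $L=4R'$.

Let $z$ be as in (1). By \eqref{eq:linear}, $R'\leq|f_n(z)|\leq L'$ for large $n$. So $f_n(z)=\psi_{j,n}(w)$ with $w\in Q$.
The principal square root $\sqrt w$ also lies in $Q$. Hence $z'=\psi_{j,n}(\sqrt w)$ satisfies $|z'|>R$ and $f_n(z')=f_n(z)$.

By Theorem \ref{thm:uniform}, the bound $|f_n(z)|\leq L'$ keeps $w$, and therefore $\sqrt w$, at a definite distance from $1$.
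The same theorem then gives $|z'|\leq L''$ for a constant $L''\geq L'$ independent of $n$ and $z$.
Since $g$ is injective on $\{|z|>R/2\}$, the map $f_n$ is injective on $\{R\leq|z|\leq L''\}$ for large $n$. Thus $z=z'\in B_{j,n}$.

(2) For large $n$, the root $\xi_{j,n}$ lies outside the disk, and $|f_n|<L'$ on its boundary.
If $B_{j,n}$ meets the disk, take $w$ of least modulus with $|\psi_{j,n}(w)|\leq L'$.
Then $w\neq0$ and $|\psi_{j,n}(w)|=L'$. So $|\psi_{j,n}(w^2)|<L'$, contrary to the choice of $w$.
\end{proof}

\section{Bounded and unbounded hyperbolic components}\label{sec:bdd}

\subsection{Bounded depth implies compactness}
We can now run the cutting argument.

\begin{proof}[Proof of Theorem \ref{thm:depth}]
Let $f_n\in\QM_d$ satisfy $\nu(f_n)\leq N$, and normalize a subsequence as in \S\ref{subsec:limit}.
We must show that $k=d$. Suppose that $k<d$.
By a \emph{contact point} we mean a finite point of $f_n^{-N}(\infty)$.

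Let $j\leq k$, and let $x\in\partial B_{j,n}$ be a contact point.
Write $x=\lim_i\psi_{j,n}(w_i)$ with $w_i\to w$.
Corollary \ref{cor:one}, applied to the single map $f_n$, gives $w^{2^N}=1$ and $w\neq1$.
By Theorem \ref{thm:uniform}, there is therefore a constant $A$ with $|x|\leq A$ for all such $x$ and all large $n$.

Let $L$ be given by Proposition \ref{prop:back}. Choose $L'>\max\{A,4^NL\}$, and let $S$ be the circle $\{|z|=L'\}$.
By \eqref{eq:linear}, for large $n$ we have
$$
L\leq|f_n^i(z)|\leq L'\qquad(z\in S,\ 0\leq i\leq N).
$$
In particular, $S$ contains no contact point.
Suppose that $z\in S$ lies in a bubble of level $N$, say $f_n^N(z)\in B_{j,n}$.
Part (2) of Proposition \ref{prop:back} gives $j\leq k$, and $N$ applications of part (1) give $z\in B_{j,n}$.
So the only bubbles of level $N$ that meet $S$ are $B_{1,n},\dots,B_{k,n}$.

Follow a chain of level $N$ from $B_{1,n}$ to $B_{d,n}$. Its first contact point lies inside $S$, by the choice of $A$.
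Suppose that the chain enters a bubble at a contact point inside $S$.
If the bubble is one of $B_{1,n},\dots,B_{k,n}$, then the next contact point lies inside $S$, again by the choice of $A$.
Otherwise the bubble misses $S$. It then lies inside $S$, and so does the next contact point.
By induction, $B_{d,n}$ has a boundary point inside $S$. This contradicts Proposition \ref{prop:back}(2).
\end{proof}

\subsection{The classification}
We use the following standard quasiconformal surgery; see \cite{McM} and \cite{Mil12}.

\begin{prop}\label{prop:surgery}
Let $f$ be a hyperbolic rational map with connected Julia set.
Let $B$ be a fixed Fatou component on which $f$ is conformally conjugate to a Blaschke product $b_0$ fixing $0$.
Let $b_t$ be a path of Blaschke products of the same degree fixing $0$.

Then there is a path of hyperbolic rational maps $f_t$, with $f_0=f$, such that $f_t$ is conformally conjugate to $b_t$ on the continuation of $B$, and to $f$ on the continuation of every other fixed Fatou component.
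The fixed points of $f$ are sent to their continuations by a $K$-quasiconformal homeomorphism of $\Chat$, where $K$ is uniform when $b_0$ and $b_t$ range over a compact set.
\end{prop}

If a rational map $f$ of degree $d$ fixes $\infty$ and has $d$ attracting fixed points $\xi_j\in\C$ with multipliers $\lambda_j$, then partial fractions give
\begin{equation}\label{eq:weights}
\frac1{z-f(z)}=\sum_{j=1}^d\frac1{(1-\lambda_j)(z-\xi_j)}.
\end{equation}
In particular, $f$ is a Newton map when all $\lambda_j$ vanish.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that $\mathcal H\subset\QM_d$.
Julia sets of hyperbolic maps move holomorphically \cite{MSS}. The motion carries along the bubbles, the preimages of $\infty$ and the incidences between them.
So $\nu$ is constant on $\mathcal H$. It is finite by Corollary \ref{cor:finite}, and $\mathcal H$ is bounded by Theorem \ref{thm:depth}.

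Now suppose that the maps in $\mathcal H$ have degree $m\geq3$ on $B_1$. For $0<a<1$, put
$$
b_a(w)=w^{m-1}\,\frac{a-w}{1-aw}.
$$
The Blaschke products of degree $m$ with a multiple zero at $0$ form a path connected set.
By Proposition \ref{prop:surgery} and \eqref{eq:weights}, there is $f_a\in\mathcal H$ that is conformally conjugate to $b_a$ on $B_1(f_a)$.

Let $\epsilon=(1-a)/(1+a)$. In the coordinate $y=\epsilon^{-1/2}(1-w)/(1+w)$, the map $b_a$ becomes a self-map $\beta_a$ of the right half-plane $\mathbb H$, with fixed point $\epsilon^{-1/2}$.
The factor $(a-w)/(1-aw)$ equals $(y-\sqrt\epsilon)/(y+\sqrt\epsilon)$, and a direct computation gives
$$
\beta_a(y)\longrightarrow\beta(y)=(m-1)y+\frac1y\qquad(a\to1),
$$
locally uniformly on $\mathbb H$. The limit has the critical point $y_0=(m-1)^{-1/2}$.

Assume that $\mathcal H$ is bounded. Along a sequence $a\to1$, suitable representatives $f_a$ converge uniformly on $\Chat$ to a Newton map $f_*$ of degree $d$.
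Let $u_a\colon\mathbb H\to B_1(f_a)$ conjugate $\beta_a$ to $f_a$.
These maps omit a fixed neighborhood of another root, so we may assume that $u_a\to u$.
Then $f_*\circ u=u\circ\beta$, and $c=u(y_0)$ is a critical point of $f_*$.

If $u$ is constant, then $c$ is fixed, so it is a root.
Otherwise $u(\mathbb H)$ is a forward invariant domain that omits an open set. It lies in a fixed Fatou component containing the critical point $c$.
This component is the immediate basin of an attracting or parabolic fixed point, hence of a root.

In both cases, $c$ and a root lie in a domain that is compactly contained in an immediate basin of $f_*$.
For $a$ close to $1$, this domain lies in an immediate basin of $f_a$, which must be $B_1(f_a)$ because it contains $u_a(y_0)$.
So the hyperbolic distance in $B_1(f_a)$ from $u_a(y_0)$ to the root stays bounded.
But this distance equals $d_{\mathbb H}(y_0,\epsilon^{-1/2})$, which tends to infinity.
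Hence $\mathcal H$ is unbounded.
\end{proof}

\subsection{From superattracting to attracting fixed points}

\begin{proof}[Proof of Corollary \ref{cor:pared}]
Every rational map has a fixed point that is repelling or has multiplier $1$, and its Julia set is connected if there is only one \cite{Shi}.
So each map in $\mathcal K$ has connected Julia set and exactly one repelling fixed point, which we place at $\infty$.
The definition of $\nu$ makes sense on $\mathcal K$, and $\nu$ is constant there.

Suppose that all $d$ immediate basins have degree two, and let $f\in\mathcal K(r)$.
Quadratic Blaschke products that fix $0$ with multiplier of modulus at most $r$ form a compact set.
Applying Proposition \ref{prop:surgery} to each basin, we obtain a map $\tilde f\in\QM_d\cap\mathcal K$.
Its fixed points are the images of those of $f$ under a $K$-quasiconformal map, with $K=K(r,d)$.
By Corollary \ref{cor:finite} and Theorem \ref{thm:depth}, the roots of $\tilde f$ range over a compact set of configurations, up to affine maps.
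Hence so do the attracting fixed points of $f$.
For distinct $\xi_j$ and $|\lambda_j|\leq r$, formula \eqref{eq:weights} defines a map of degree exactly $d$ that depends continuously on these data.
So $\mathcal K(r)$ has compact closure.

If some basin has degree at least three, then Proposition \ref{prop:surgery} shows that $\mathcal K(0)$ contains a hyperbolic component of Newton maps with this property.
By Theorem \ref{thm:main}, that component is unbounded in $\NM_d$.
A superattracting fixed point cannot collide with another fixed point along a sequence that converges to a map of degree $d$.
So the component is also unbounded in $\mathcal M_d$.
\end{proof}

\end{document}
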